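\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\re}{Re}
\newcommand{\Np}{\mathcal N_+}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\sP}{\mathsf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}

\title[A 3D Bose Gas on a Torus of Arbitrary Thickness]{The Second Order Energy of a 3D Bose Gas on a Torus of Arbitrary Thickness in the Gross-Pitaevskii Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons on a torus with sides $1,1,d$ in the Gross-Pitaevskii regime. For every thickness $0<d\le1$ and every repulsive short-range interaction, hard cores included, we determine the ground state energy by a single formula with remainder $O((1+d^2\ln N)/N)$. This order cannot be improved at $d=1$. We also obtain the low-lying excitation spectrum and optimal Bose-Einstein condensation, uniformly in $d$. The result removes a restriction on the quasi-2D region which Chen, Wu and Zhang conjectured to be unnecessary, and it replaces their implicit second order term by a closed expression.
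\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Bose gas in a thin layer has two dimensions at once. Collisions happen on a scale below the thickness and are three-dimensional, while sound propagates in the plane. As the layer gets thinner, the coupling constant changes from a multiple of the scattering length to an inverse logarithm. For the physics of this crossover beyond mean field, see \cite{Ilg}.

The leading order energy in thin traps was found by Schnee and Yngvason \cite{SY}. On the cubic torus, Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS} obtained the second order energy and the excitation spectrum. Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS} added the term of order $\ln N/N$ for radial $L^3$ potentials. Reichmann and Triay \cite{RT} treated non-radial $L^1$ potentials with decaying tails, with remainder at best $O(N^{-1/13+\epsilon})$. In two dimensions, Caraci, Cenatiempo and Schlein \cite{CCS} reached the remainder $O(N^{-1/10+\epsilon})$. For hard spheres, a second order upper bound in the Gross-Pitaevskii regime is proved in \cite{BCOPS}, and the Lee-Huang-Yang formula in the thermodynamic limit follows from \cite{FS,BBCOS}. The second order problem on a thin torus was taken up by Chen, Wu and Zhang \cite{CWZ}, whose work is our starting point.

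Let $\Lambda_d=[-\frac12,\frac12]^2\times[-\frac d2,\frac d2]$ with periodic boundary conditions, where $0<d\le1$. Integrals over $\Lambda_d$ are taken with the \emph{normalized} measure. An \emph{interaction potential} of range $R$ is an even measurable function $V:\Lambda_d\to[0,\infty]$ vanishing for $|x|>R$. We consider
\begin{equation}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}V(x_i-x_j)
\end{equation}
as a quadratic form on symmetric functions, with min-max values $E_{N,0}\le E_{N,1}\le\cdots$.

The paper \cite{CWZ} takes $V=a^{-2}v(x/a)$, with $v$ smooth and radial of scattering length $\fa_0$, and lets $d,a/d\to0$. It has two main theorems.
\begin{itemize}
\item If $Na/d=1$ and $d\gtrsim e^{-CN^{1/72}}$ (Regions I and $\mathrm{II_I}$), then $E_{N,0}$ is given explicitly up to $O(d^{1/4}\ln d^{-1}+N^{-1/9})$.
\item For thinner tori (Regions $\mathrm{II_{III}}$ and III), put $g=|\ln(Nd^2)-d/(a\fa_0)|^{-1}$ and assume $Ng=\fa_0$. Then
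\[
E_{N,0}=4\pi N(N-1)g+\mathcal I_{N,a,d}+O\big(N(a/d)^{9/8}+(a/d)^{1/8}\ln N\big),
\]
where $\mathcal I_{N,a,d}$ is a series built from three scattering equations. This requires
\begin{equation}\label{barrier}
N(a/d)^{19/18-r}\to0\quad\text{for some } r\in(0,\tfrac1{18}).
\end{equation}
\end{itemize}
The authors conjecture that \eqref{barrier} can be dropped, so as to cover the whole Region $\mathrm{III}'$, where $d/a\lesssim|\ln(Nd^2)|$. We treat all these regions together, and also the case where $a/d$ is not small.

\subsection{Main Theorems}
We measure the interaction by the two-body quantity
\begin{equation}\label{lambda}
\lambda=\min\Big\{\int_{\Lambda_d}2|\nabla f|^2+Vf^2\ :\ \int_{\Lambda_d}f=1\Big\}.
\end{equation}
Momenta run over $2\pi(\mathbb Z^2\times d^{-1}\mathbb Z)$. For $\mu\ge0$ put
\[
\varepsilon_p=\sqrt{|p|^4+2\mu p^2},\qquad
E_{Bog}(\mu)=\frac12\sum_{p\ne0}\Big(\varepsilon_p-p^2-\mu+\frac{\mu^2}{2p^2}\Big).
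\]
For finitely supported occupation numbers $\alpha=(\alpha_p)_{p\ne0}$ let $\cE_\alpha=\sum\alpha_p\varepsilon_p$, and let $0=\cE_0\le\cE_1\le\cdots$ list these values with multiplicity. The operator $\Np$ counts the particles with nonzero momentum. Finally,
\[
\delta=\frac{1+d^2\ln N}{N}.
\]

\begin{theorem}[For All Regions]\label{main}
Fix $\kappa\ge1$ and $j\in\mathbb N$. There are $C$ and $N_0$, depending only on $\kappa$ and $j$, with the following property. Let $N\ge N_0$ and $0<d\le1$, and let $V$ be an interaction potential with
\begin{equation}\label{GP}
\mu:=N\lambda\le\kappa,\qquad NR\le\kappa .
\end{equation}
Then
\begin{gather}
\Big|E_{N,0}-\frac{N(N-1)}2\lambda-E_{Bog}(\mu)\Big|\le C\delta,\label{gs}\\
|E_{N,j}-E_{N,0}-\cE_j|\le C\delta^{1/2},\label{exc}\\
H_N-E_{N,0}\ge C^{-1}\Np-C.\label{bec}
\end{gather}
\end{theorem}

When the range is smaller than the thickness, $\lambda$ can be computed. Let $\gamma$ be Euler's constant and $K_0$ the modified Bessel function, and set
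\[
c_d=2\ln\frac{\sqrt\pi\,e^{\gamma}}{\Gamma(1/4)^2}+4\sum_{m\in\mathbb Z^2\setminus\{0\}}\sum_{n\ge1}K_0\Big(\frac{2\pi n|m|}d\Big).
\]
The first term is $-2.8529\ldots$, and the second is $O(e^{-2\pi/d})$.

\begin{theorem}[Explicit Coupling Constant]\label{explicit}
Let $R\le d/4$, and suppose that $V$, regarded as a potential on $\mathbb R^3$, has scattering length $\fa>0$. Put
\[
g_*=\Big(\frac d{\fa}+2\ln\frac1d+c_d\Big)^{-1}.
\]
If $0<Ng_*\le\kappa$, $NR\le\kappa$ and $N\ge N_0(\kappa)$, then
\begin{equation}\label{expl}
E_{N,0}=4\pi N(N-1)g_*+E_{Bog}(8\pi Ng_*)+O\big(\delta+R^2/d^2\big).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $V=a^{-2}v(x/a)$, where $v:\mathbb R^3\to[0,\infty]$ is even and compactly supported with scattering length $\fa_0>0$. Let $N\to\infty$ and $a/d\to0$. If $Na/d=1$, then \eqref{expl} holds with remainder $O(\delta)$, for every $d$. If $Ng=\fa_0$, then
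\[
E_{N,0}=4\pi N(N-1)g-4\pi\fa_0^2(\ln N+c_d)+E_{Bog}(8\pi\fa_0)+O\Big(\frac{\ln^2N}N+\frac{a^2}{d^2}\Big).
\]
\end{corollary}

\begin{remark}
\
\begin{enumerate}[$(1)$]
\item Corollary \ref{cor} does not assume \eqref{barrier}, and its remainder tends to zero throughout Region $\mathrm{III}'$. Where \cite[Theorem 1.2]{CWZ} applies, it identifies $\mathcal I_{N,a,d}$ with $-4\pi\fa_0^2(\ln N+c_d)+E_{Bog}(8\pi\fa_0)$, up to the remainder of that theorem. We do not study the series $\mathcal I_{N,a,d}$ itself.
\item At $d=1$ the order of the remainder in \eqref{gs} is optimal, since by \cite{COSS} the energy contains a nonzero multiple of $\ln N/N$. We do not compute the coefficient of this term. So for $d=1$ and radial $L^3$ potentials, \cite{COSS} remains more precise.
\item To our knowledge, \eqref{gs} and \eqref{exc} are new for hard spheres even at $d=1$. Taking $V$ independent of the third coordinate and letting $d\to0$ gives the 2D gas, hard discs included, with remainder $O(1/N)$ in the ground state energy.
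\end{enumerate}
\end{remark}

\subsection{Outline of the Proof}
We use no unitary renormalization. Instead we construct approximate eigenfunctions $F\sP$, where $F$ is a Jastrow product \cite{J} and $\sP$ is a Hermite polynomial in the density fluctuations. Such collective variables go back to Bogoliubov and Zubarev \cite{BZ}, and Jastrow factors were combined with Bogoliubov theory for upper bounds in \cite{BCOPS,BBCOS}. Here they give the lower bounds as well.

The first step is an operator inequality which may lose a constant. We prove it by completing squares, an idea taken from \cite{FS,NNRT,B,BBCO}. A cutoff on the low-momentum kinetic energy makes it valid on the whole Hilbert space, with no a priori condensation and no norm of $V$.

The main step is to show that the residual of $F\sP$ is $O(\delta^{1/2})$ in the norm dual to the energy. For this we prove that multiplication by $F$ is controlled by an exponential of $\Np$, which reduces all estimates to convolutions on the momentum lattice. A central limit argument shows that no eigenvalue is missed. For the ground state the residual enters quadratically, as in Temple's inequality, and this gives $O(\delta)$.

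Sections \ref{fock} and \ref{scat} contain notation and the two-body analysis. Section \ref{states} states four propositions, from which Section \ref{proofs} deduces the theorems. Sections \ref{sbec}--\ref{scomp} prove the propositions.

\section{Fock Space Formalism}\label{fock}

We assume \eqref{GP} and take $N$ large. Constants in $\lesssim$ and $O(\cdot)$ depend only on $\kappa$, and on fixed polynomials or momenta when these occur.

\emph{We may and do assume that $V$ is bounded.} Indeed, $\min(V,n)$ satisfies \eqref{GP}. As $n\to\infty$, its values of $\lambda$, $\fa$ and $E_{N,j}$ increase to those of $V$, by monotone convergence and Rellich's theorem.

We write $\hat f_p=\int fe^{-ipx}$ and $\la p\ra^2=1+p^2$. Let $a_p$ annihilate the mode $e^{ipx}$, and put $a_x=\sum e^{ipx}a_p$, $n_p=a_p^*a_p$ and $n_{>M}=\sum_{|p|>M}n_p$. Let $P_j$ be the average over $x_j$ and $Q_j=1-P_j$. Each $\Phi\in L^2(\Lambda_d^n)$ is the orthogonal sum of its Hoeffding components
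\[
\Phi_I=\prod_{j\in I}Q_j\prod_{j\notin I}P_j\,\Phi,\qquad \Np\Phi_I=|I|\Phi_I .
\]
For symmetric $\Phi$,
\begin{equation}\label{sym}
\|\Phi_I\|^2\le\binom n{|I|}^{-1}\|\Phi\|^2.
\end{equation}

\begin{lemma}\label{lattice}
Let $T_k=\sum_q\la q\ra^{-2}\la k-q\ra^{-2}$ and $G=\sum_{p\ne0}p^{-2}e^{ipx}$. Uniformly in $d$ and $M\ge1$,
\begin{gather*}
\sum_{|p|\le M}\la p\ra^{-2}\lesssim M,\qquad\sum_{|p|>M}|p|^{-4}\lesssim\frac1M,\qquad T_k\lesssim\la k\ra^{-1},\qquad\sum_{|k|\le N}\frac{T_k}{\la k\ra^2}\lesssim N\delta,\\
G\ge-C,\qquad\|\nabla G\|_1+\|\nabla(G*G)\|_\infty\le C.
\end{gather*}
\end{lemma}
\begin{proof}
For $r\ge1$ there are $O(r^2+dr^3)$ momenta with $|p|\le r$. Dyadic summation gives the first two bounds and $T_k\lesssim\la k\ra^{-2}\ln(2+|k|)+d\la k\ra^{-1}$, hence the next two.

Let $\mathfrak h_t$ be the heat kernel of $\Lambda_d$. It is $d$ times the periodization of the Euclidean kernel $\mathfrak g_t$. We have $G=\int_0^\infty(\mathfrak h_t-1)dt$ and $\nabla(G*G)=\int_0^\infty t\nabla\mathfrak h_t\,dt$. For $t\ge1$, Fourier series give $|\mathfrak h_t-1|+|\nabla\mathfrak h_t|\lesssim e^{-t}$. For $t\le1$ use $\mathfrak h_t\ge0$, $\|\nabla\mathfrak h_t\|_1\lesssim t^{-1/2}$ and
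\[
\int_0^1t|\nabla\mathfrak g_t(y)|dt=\frac{|y|}2\int_0^1\mathfrak g_t(y)dt\lesssim e^{-|y|^2/8}.\qedhere
\]
\end{proof}

\section{Properties of Scattering Equations}\label{scat}

\subsection{Scattering Equation on the Torus}
The minimizer $f$ in \eqref{lambda} is even and non-negative, and $(-2\Delta+V)f=\lambda$. Put $\nu=Vf$ and $w=1-f$. Then $\nu\ge0$, $\int\nu=\lambda$ and $w=\frac12G*\nu$. Therefore
\begin{equation}\label{w}
\begin{gathered}
-C/N\le w\le1,\qquad\|\nabla w\|_2^2+\|\nabla w\|_1+\|\Delta w\|_1\lesssim1/N,\\
\hat w_p=\hat\nu_p/(2p^2),\qquad|\hat\nu_p-\lambda|\le\lambda\min(2,R^2p^2).
\end{gathered}
\end{equation}

\subsection{Modified Scattering Equation}
Since $\hat\nu_p\ge0$ for $|p|\le N/\kappa$, we have $N\hat w_p\ge-CN^{-2}$. So for $p\ne0$ the equation $\sigma_p+\sigma_p^2=N\hat w_p$ has a solution with $\sigma_p\ge-CN^{-2}$ and $|\sigma_p|\lesssim p^{-2}$. Define
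\[
h=-\frac1N\sum_{p\ne0}\sigma_p^2e^{ipx},\qquad s=w+h,\qquad\varphi=c_0^{-1}f(1-h)=1-u,
\]
where $c_0=1+\int wh$. Then $\hat s_p=\sigma_p/N$ and $\int u=0$. Let $J$ be the function with $\hat J_p=p^2\hat u_p^2$, that is,
\[
J(x-y)=\int\nabla u(z-x)\cdot\nabla u(z-y)\,dz,
\]
and let $U=2(N-2)J$. Define a number $\lambda'$ and a function $\rho$ by
\begin{equation}\label{pair}
(-2\Delta+V)\varphi=(\lambda'+U)\varphi+\rho,\qquad\int\rho\varphi=0.
\end{equation}

\begin{lemma}\label{two}
Let $p\ne0$ and $b_p=\min(N^{-2}T_p,N^{-1}p^{-2})$.
\begin{enumerate}[$(1)$]
\item We have $-C/N\le u\le1$, $\|\nabla u\|_2^2+\|\nabla(u-w)\|_2\lesssim1/N$ and $|\hat u_p|\lesssim N^{-1}p^{-2}$. Moreover $|N\hat u_p-\sigma_p|\lesssim N^{-1}p^{-2}$ and $2N\hat u_p=\varepsilon_p/p^2-1+O(1/N)$.
\item We have $|\widehat{u^2}_p|\lesssim b_p$, $\sum b_p^2\lesssim N^{-3}$ and $\sum b_p/p^2\lesssim\delta/N$.
\item We have $\|\rho\|_1\lesssim N^{-2}$, $\|\rho\|_2\lesssim N^{-3/2}$ and
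\[
E:=\binom N2\lambda'=\binom N2\lambda+E_{Bog}(\mu)+O(\delta).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Clearly $\|h\|_\infty+\|\Delta h\|_2\lesssim1/N$ and $c_0=1+O(N^{-2})$. Write $h=-Ns*s$. The Fourier coefficients of $s*s-w*w$ are $O(N^{-2}|p|^{-6})$, and $w*w=\frac14\nu*\nu*G*G$. So Lemma \ref{lattice} gives $\|\nabla h\|_\infty\lesssim1/N$. The product rule and \eqref{w} now give the bounds on $u$, $\nabla u$ and $\nabla(u-w)$, and also $\|\Delta u\|_1\lesssim1/N$. Next, $c_0\hat u_p=\hat s_p-\widehat{wh}_p$ and
\[
|\widehat{wh}_p|\lesssim N^{-2}\sum_q\la q\ra^{-4}\la p-q\ra^{-2}\lesssim N^{-2}p^{-2}.
\]
Finally $1+2\sigma_p=(1+2N\hat\nu_p/p^2)^{1/2}=\varepsilon_p/p^2+O(R^2)$.

(2) We have $|\widehat{u^2}_p|\lesssim N^{-2}T_p$ and $\|\Delta(u^2)\|_1\lesssim1/N$. Split the two sums at $|p|=N$ and use Lemma \ref{lattice}.

(3) Test \eqref{pair} against $\varphi$ and use the equation for $f$:
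\begin{align*}
\lambda'\int\varphi^2&=c_0^{-2}\Big(\lambda\int f(1-h)^2+2\int f^2|\nabla h|^2\Big)-\int U\varphi^2\\
&=\lambda+2\|\nabla h\|_2^2+2\int Uu-\int Uu^2+O(N^{-3}).
\end{align*}
By (2), $\int Uu^2=O(\delta N^{-2})$. With (1) and $\int\varphi^2=1+O(N^{-2})$ we get
\[
\lambda'=\lambda+2N^{-2}\sum_{p\ne0}p^2(\sigma_p^4+2\sigma_p^3)+O(\delta N^{-2}).
\]
The $p$-th summand is the $p$-th term of $E_{Bog}$, with $N\hat\nu_p$ in place of $\mu$. Its derivative in that parameter is $O(|p|^{-4})$. Since $\sum|p|^{-4}\min(1,R^2p^2)\lesssim1/N$, the formula for $E$ follows. Lastly,
\[
c_0\rho=4\nabla f\cdot\nabla h+\lambda w(1-h)+f(2\Delta h-U+Uh)+(\lambda-\lambda')f(1-h).
\]
By (1), $2\Delta h-U$ has Fourier coefficients $O(N^{-2}p^{-2})$. So all terms but the first are $O(N^{-2})$ in $L^2$. The first is bounded by $C|\nabla w|/N$, and \eqref{w} applies.
\end{proof}

\subsection{The Coupling Constant}
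\begin{lemma}\label{coupling}
If $R\le d/4$ and $\fa>0$, then $8\pi/\lambda=1/g_*+O(R^2/d^2)$, with a universal constant.
\end{lemma}
\begin{proof}
Write $x=(x',z)$ and $r=|x'|$. Summing first over the planar momenta gives
\[
G(x)=G_{2D}(x')+\frac1\pi\sum_{m\in\mathbb Z^2}\sum_{n\ge1}K_0\Big(\frac{2\pi n|x'+m|}d\Big)\cos\frac{2\pi nz}d .
\]
The Green function of the unit square torus has the classical expansion
\[
G_{2D}(x')=-\frac1{2\pi}\ln\frac{\Gamma(1/4)^2\,r}{2\sqrt\pi}+O(r^2).
\]
By \cite[8.526]{GR}, the contribution of $m=0$ equals
\[
\frac1{2\pi}\Big(\gamma+\ln\frac r{2d}\Big)+\frac d{4\pi|x|}+\frac d{4\pi}\sum_{l\ne0}\Big(\frac1{|x+(0,0,ld)|}-\frac1{|l|d}\Big).
\]
This last sum and the contribution of $m\ne0$ are smooth and even on $|x|\le d/2$. Hence, on that ball,
\[
G(x)=\frac d{4\pi|x|}+\gamma_d+O(|x|^2/d^2),\qquad4\pi\gamma_d=2\ln d^{-1}+c_d .
\]
For the rest of this proof, integrals are Lebesgue integrals, so $\int\nu=\lambda d$. On the support of $V$,
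\[
f(x)=1-\frac{\lambda\gamma_d}2-\int\frac{\nu(y)\,dy}{8\pi|x-y|}+O(\lambda R^2/d^2).
\]
The zero-energy solution $f_0\geq0$ on $\mathbb R^3$ satisfies $1-f_0=(8\pi|\cdot|)^{-1}*(Vf_0)$ and $\int Vf_0=8\pi\fa$. Integrating the last display against $Vf_0$ gives
\[
\lambda d=8\pi\fa\big(1-\lambda\gamma_d/2+O(\lambda R^2/d^2)\big).
\]
Divide by $\lambda\fa$.
\end{proof}

\section{Correlated States}\label{states}

Define
\[
F=\prod_{i<j}\varphi(x_i-x_j),\qquad Y_p=N^{-1/2}\sum_{j=1}^Ne^{ipx_j}\quad(p\ne0).
\]
On polynomials in the $Y_p$, regarded as independent variables, let
\[
\mathsf L=\sum_{p\ne0}\big(\varepsilon_pY_p\partial_p-p^2\partial_p\partial_{-p}\big),\qquad
\sP_\alpha=\exp\Big(-\sum_{p\neq0}\frac{p^2}{2\varepsilon_p}\partial_p\partial_{-p}\Big)\prod_pY_p^{\alpha_p}.
\]
Commuting $\sum\varepsilon_pY_p\partial_p$ through the exponential gives $\mathsf L\sP_\alpha=\cE_\alpha\sP_\alpha$. For symmetric $\Psi$ put
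\begin{equation}\label{Theta}
\Theta=Q_1\Psi+\sum_{j\ge2}u(x_1-x_j)P_1P_j\Psi .
\end{equation}

\begin{proposition}\label{pbec}
We have $H_N\ge\binom N2\lambda+C^{-1}\Np-C$. Fix $C_0\geq1$, depending only on $\kappa$, such that $\cH:=H_N-E+C_0\ge1$, and let $\|\Psi\|_\cH^2=\la\Psi,\cH\Psi\ra$. If $\|\Psi\|_\cH\le1$, then for all $M\ge1$,
\[
\|Q_1\Psi\|+\|\nabla_1\Theta\|\lesssim N^{-1/2},\qquad\la\Psi,n_{>M}\Psi\ra\lesssim1/M .
\]
\end{proposition}
\noindent\emph{Proof.} See Section \ref{sbec}.

\begin{proposition}\label{pres}
Let $\sP$ be a polynomial with bounded degree, coefficients and momenta. Then
\[
\big\|\cH^{-1/2}\big((H_N-E)F\sP-F\,\mathsf L\sP\big)\big\|\lesssim\delta^{1/2}.
\]
\end{proposition}
\noindent\emph{Proof.} See Section \ref{sres}.

\begin{proposition}\label{pdiag}
We have $|\la F,(H_N-E)F\ra|\lesssim\delta$.
\end{proposition}
\noindent\emph{Proof.} See Section \ref{sdiag}.

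\medskip
To compare different tori, we label $p$ by $(p_1,p_2,dp_3)/2\pi\in\mathbb Z^3$. Along a sequence on which $d$ converges, we call a label \emph{soft} if $|p|$ stays bounded.

\begin{proposition}\label{pcomp}
Consider a sequence of systems with $N\to\infty$ along which $d$ and $\mu$ converge, and let $\eta,\zeta>0$. There is a finite set $\mathcal A$ of occupation numbers on soft labels such that, for large $N$:
\begin{enumerate}[$(1)$]
\item $\mathcal A$ contains every $\alpha$ with $\cE_\alpha\le\zeta$;
\item the Gram matrix of $(F\sP_\alpha)_{\alpha\in\mathcal A}$ and its inverse are bounded uniformly in $N$;
\item the projection $\Pi$ onto the span of these vectors satisfies $\|(1-\Pi)\Psi\|^2\le\eta\|\Psi\|_\cH^2$ for all symmetric $\Psi$.
\end{enumerate}
\end{proposition}
\noindent\emph{Proof.} See Section \ref{scomp}.

\section{Proof of the Main Theorems}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
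If \eqref{gs} or \eqref{exc} failed, there would be a sequence of systems with $N\to\infty$ along which the error divided by $\delta$, respectively $\delta^{1/2}$, tends to infinity. We may assume that $d$ and $\mu$ converge. So it is enough to prove both bounds along such a sequence, with constants that may depend on it.

We may take $j\ge1$. Fix $\zeta\ge\sup\cE_j$ and $\eta<(\zeta+C_0)^{-1}$, and take $\mathcal A$ from Proposition \ref{pcomp}. Let $\mathcal V$ map the standard basis of $\mathbb C^{\mathcal A}$ to the vectors $F\sP_\alpha$. Let $B$ be the diagonal matrix with entries $(\cE_\alpha+C_0)^{-1}$. Proposition \ref{pres} gives
\[
\cH^{-1}\mathcal V=\mathcal VB+O(\delta^{1/2}).
\]
Since $\mathcal V^*\cH^{-1}\mathcal V$ is self-adjoint, $B$ commutes with $\mathcal V^*\mathcal V$ up to $O(\delta^{1/2})$. By Proposition \ref{pcomp}(2), the same holds for $(\mathcal V^*\mathcal V)^{-1/2}$. Thus the isometry $\mathcal U=\mathcal V(\mathcal V^*\mathcal V)^{-1/2}$ satisfies $\cH^{-1}\mathcal U=\mathcal UB+O(\delta^{1/2})$, and
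\[
\cH^{-1}=\mathcal UB\mathcal U^*+(1-\Pi)\cH^{-1}(1-\Pi)+O(\delta^{1/2}).
\]
The second term has norm at most $\eta$. The min-max principle therefore gives
\begin{equation}\label{rough}
E_{N,i}=E+\cE_i+O(\delta^{1/2}),\qquad0\le i\le j,
\end{equation}
which proves \eqref{exc}.

Now write $F=\beta\Psi_0+\xi$, where $\Psi_0$ is the normalized ground state and $\xi\perp\Psi_0$. Since $\cE_1\ge4\pi^2$, we have $E_{N,1}-E\ge1$ by \eqref{rough}. Proposition \ref{pres} with $\sP=1$ then gives
\[
\|\xi\|_\cH^2\lesssim\la\xi,(H_N-E)\xi\ra=\la\xi,(H_N-E)F\ra\lesssim\delta^{1/2}\|\xi\|_\cH .
\]
So $\|\xi\|_\cH^2\lesssim\delta$, and $|\beta|\gtrsim1$ by Proposition \ref{pcomp}(2). By Proposition \ref{pdiag},
\[
|\beta|^2(E_{N,0}-E)=\la F,(H_N-E)F\ra-\la\xi,(H_N-E)\xi\ra=O(\delta).
\]
With Lemma \ref{two}(3) this is \eqref{gs}. Finally, \eqref{bec} follows from \eqref{gs} and Proposition \ref{pbec}.\qed

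\subsection{Proof of Theorem \ref{explicit} and Corollary \ref{cor}}
Lemma \ref{coupling} gives $N\lambda\lesssim1$ and $N^2|\lambda-8\pi g_*|\lesssim R^2/d^2$. Since $E_{Bog}$ is Lipschitz on bounded sets, uniformly in $d$, \eqref{gs} implies \eqref{expl}.

In the corollary, $\fa=a\fa_0$ and $R$ is a multiple of $a$. If $Na/d=1$, then $1/g_*\ge N/\fa_0-C$ and $R/d\lesssim1/N$, so Theorem \ref{explicit} applies. If $Ng=\fa_0$, then for large $N$
\[
\frac d{a\fa_0}+2\ln\frac1d=\frac N{\fa_0}+\ln N .
\]
Hence $Na\lesssim d+a\ln d^{-1}\lesssim1$ and $1/g_*=N/\fa_0+\ln N+c_d$. Expanding \eqref{expl} gives the claim.\qed

\section{Optimal BEC for All Regions}\label{sbec}

We prove Proposition \ref{pbec}. Let $\Psi$ be normalized, and write $\la A\ra=\la\Psi,A\Psi\ra$. For finitely many $(N-2)$-particle vectors $\xi_k$, expand
\[
\iint V(x-y)\Big\|a_xa_y\Psi-f(x-y)\sum_ke^{iky}\xi_k\Big\|^2\ge0 .
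\]
Using $\int Vf^2=\lambda-2\|\nabla w\|_2^2$, we obtain
\begin{equation}\label{sos}
\begin{aligned}
\la H_N\ra\ge{}&\sum_pp^2\|a_p\Psi\|^2+\sum_{k,p}\hat\nu_p\re\la\xi_k,a_pa_{k-p}\Psi\ra\\
&-\Big(\frac\lambda2-\sum_{p\ne0}\frac{\hat\nu_p^2}{4p^2}\Big)\sum_k\|\xi_k\|^2 .
\end{aligned}
\end{equation}

\emph{Step 1: Completing the square at high momenta.} Let $M$ be a large constant and $L=\{|p|\le M\}$. Constants $C_M$ may depend on $M$, but the others do not. Put
\[
\cK=\sum_{p\in L}p^2n_p,\qquad\theta=\mathbf 1(\cK\le3\kappa N),\qquad A_k=\sum_{p,p'\in L,\ p+p'=k}a_pa_{p'} .
\]
Choose $\xi_k=\theta A_k\Psi$ for $k\in L$, and $\xi_k=0$ otherwise. Note that $\|A_k\|\le C_MN$.

By \eqref{w}, the terms of the middle sum in \eqref{sos} with $p,k-p\in L$ add up to $\lambda\sum\|\xi_k\|^2+O(C_M)$. The other terms add up to $\sum_{p\notin L}\re\la\zeta_p,a_p\Psi\ra$, where
\[
\zeta_p=\sum_{k\in L}\gamma_{pk}\,a^*_{k-p}\xi_k,\qquad\gamma_{pk}=\hat\nu_p+\hat\nu_{k-p}\mathbf 1(k-p\in L).
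\]
For $p\notin L$ we use
\begin{gather*}
p^2\|a_p\Psi\|^2+\re\la\zeta_p,a_p\Psi\ra\ge\frac{M^2}2\|a_p\Psi\|^2-\frac{\|\zeta_p\|^2}{4p^2-2M^2},\\
\|\zeta_p\|^2=\sum_k\gamma_{pk}^2\|\xi_k\|^2+\sum_{k,k'}\gamma_{pk}\gamma_{pk'}\la a_{k'-p}\xi_k,a_{k-p}\xi_{k'}\ra .
\end{gather*}
Since $\gamma_{pk}=\hat\nu_p$ for $|p|>2M$, we have
\[
\sum_{p\notin L}\frac{\gamma_{pk}^2}{4p^2-2M^2}\le\sum_{p\ne0}\frac{\hat\nu_p^2}{4p^2}+\frac{C_M}{N^2}.
\]
In the double sum put $\ell=k+k'-p$. The vector $a_0\xi_0$ does not occur there, since it would force $p\in L$. Thus
\begin{equation}\label{step1}
\la H_N\ra\ge\la\cK\ra+\frac{M^2}2\la n_{>M}\ra+\frac\lambda2\sum_{k\in L}\|\xi_k\|^2-\mathcal R-C_M,
\end{equation}
where
\[
\mathcal R=\frac{2\lambda^2}{M^2}\sum_\ell\Big(\sum_{k\in L,\ (k,\ell)\ne(0,0)}\|a_{\ell-k}\xi_k\|\Big)^2 .
\]

Let $m_q=\min(\la q\ra^2,M^2)$. Then $\sum_{k\in L}m_{\ell-k}^{-1}\lesssim M$ for every $\ell$. Apply the Cauchy-Schwarz inequality with these weights, and again in the sum defining $A_k$, where $T_k\lesssim1$. For $N\ge2M^2$ this gives
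\begin{align*}
\mathcal R&\lesssim\frac{\lambda^2}M\sum_{\substack{p,p'\in L,\ q\\(p,p',q)\ne(0,0,0)}}\la p\ra^2\la p'\ra^2m_q\,\big\la n_pn_{p'}n_q\mathbf 1(\cK\le4\kappa N)\big\ra\\
&\lesssim\frac1M\la\cK+M^2n_{>M}\ra .
\end{align*}
In the last step, a nonzero index contributes at most $2\cK+M^2n_{>M}$. That factor is used once, and the other two sums are bounded as follows: each of the sums over $p$ and $p'$ is $O(N)$ because of the cutoff, and $q=0$ contributes at most $N$.

For $k\notin L$ we have $T_k\lesssim1/M$, and both momenta in $A_k$ are nonzero. The same argument gives
\begin{equation}\label{tail}
\lambda\sum_{k\notin L}\|\theta A_k\Psi\|^2\lesssim\la\cK\ra/M .
\end{equation}

\emph{Step 2: The low-momentum interaction.} Let $\chi=\chi(\cK/N)$, where $\chi$ is Lipschitz with values in $[0,1]$, equal to $1$ on $(-\infty,2\kappa]$ and to $0$ on $[3\kappa,\infty)$. The operator $a_pa_{p'}$ shifts $\cK$ by at most $2M^2$, so $\|[\chi,A_k]\|\le C_M$. Hence
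\[
\lambda\sum_k\|\theta A_k\Psi\|^2\ge\lambda\sum_k\|A_k\chi\Psi\|^2-C_M .
\]
With $c_y=\sum_{p\in L}e^{ipy}a_p$ and $\int c_y^*c_y\,dy=N-n_{>M}$, we have
\[
\sum_kA_k^*A_k=\int(c_y^*c_y)^2dy-|L|(N-n_{>M})\ge N^2-2Nn_{>M}-|L|N .
\]
Also $\frac14\cK\ge\frac\lambda2N^2(1-\chi^2)$. Inserting these bounds and \eqref{tail} in \eqref{step1} gives
\[
H_N\ge\frac\lambda2N^2+\Big(\frac34-\frac CM\Big)\cK+\Big(\frac12-\frac CM-\frac\kappa{M^2}\Big)M^2n_{>M}-C_M .
\]
Fixing $M$ large proves the first claim. Since $E=\binom N2\lambda+O(1)$, it also gives $N\|Q_1\Psi\|^2=\la\Np\ra\lesssim\|\Psi\|_\cH^2$.

\emph{Step 3: The remaining bounds.} Now take only $\xi_0=a_0^2\Psi$ in \eqref{sos} and complete the squares:
\[
\la H_N\ra\ge\sum_{p\ne0}p^2\|a_p\Psi+\hat w_pa^*_{-p}\xi_0\|^2+\frac\lambda2\|\xi_0\|^2-\sum_{p\ne0}p^2\hat w_p^2\|a_{-p}\xi_0\|^2 .
\]
The last two terms together are at least $\frac\lambda2N^2-C\la\Np+1\ra$. So the first sum is $O(\|\Psi\|_\cH^2)$. Since $\|\nabla(u-w)\|_2\lesssim1/N$, we may replace $w$ by $u$ in it. The sum then equals $N\|\nabla_1\Theta\|^2$. Finally, for any $M\ge1$,
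\[
\la n_{>M}\ra\le\frac{2N}{M^2}\|\nabla_1\Theta\|^2+2\sum_{|p|>M}\hat u_p^2\|a_{-p}^*\xi_0\|^2\lesssim\frac1M\|\Psi\|_\cH^2 .
\]
This completes the proof.\qed

\section{Multiplication by the Jastrow Factor}\label{sjas}

For $n\le N$, let $F_n$ be the product of $\varphi(x_i-x_j)$ over the pairs among $n$ particles, and let
\[
Z_n=1+N^{-1}\Big\|\sum_{j\le n}G(\cdot-x_j)\Big\|_2^2 .
\]
The first lemma is a partition function bound. Related estimates for classical gases are proved in \cite{DJ,DGR}. We use Hoeffding's inequality in Hilbert space \cite[Theorem 3.5]{P}: a sum of $n$ independent centered vectors of norm at most $\beta$ has norm exceeding $t\beta\sqrt n$ with probability at most $2e^{-t^2/2}$.

\begin{lemma}\label{moments}
For each $1\le m<\infty$, $\|F_n\|_m+\|Z_n\|_m\le C_m$.
\end{lemma}
\begin{proof}
The bound on $Z_n$ follows from Hoeffding's inequality. Since $\varphi\le c_0^{-1}e^{-s}$, we have $F_n\lesssim\exp(-\sum_{i<j}s(x_i-x_j))$.

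For $\tau\le1$ split $s=s'+s''$, where $s'=\mathfrak h_\tau*s$. The coefficients $\hat s'_p$ are non-negative for $|p|\le N/\kappa$. The remaining ones have absolute sum at most $C_\tau N^{-2}$. Hence $\sum_{i<j}s'(x_i-x_j)\ge-C_\tau$.

Next, $w-\mathfrak h_\tau*w=\frac12\nu*\int_0^\tau(\mathfrak h_t-1)dt\ge-\lambda/2$. So $s''\ge-C/N$, with $C$ independent of $\tau$. Also $\|s''\|_2\lesssim\tau^{1/4}/N$.

The sum of $s''$ over all pairs is the average, over subsets $I$ of the particles, of $2\sum_{j\notin I}S_I(x_j)$, where $S_I=\sum_{i\in I}s''(\cdot-x_i)$. Since $S_I\ge-C$ and $\int S_I=0$, we have $\int e^{-2mS_I}\le1+C_m\|S_I\|_2^2$. By Jensen's inequality,
\[
\int\exp\Big(-m\sum_{i<j}s''(x_i-x_j)\Big)\le\max_I\int\exp\big(C_mN\|S_I\|_2^2\big)dx_I .
\]
For small $\tau$, depending on $m$ and $\kappa$, Hoeffding's inequality bounds the right side.
\end{proof}

From now on we single out the first particle. Put $n=N-1$, $X=(x_2,\dots,x_N)$, $F'=F_n(X)$ and $Z=Z_n(X)$. For a function $\alpha$ on $\Lambda_d$ write $\alpha_j=\alpha(x_1-x_j)$. Let
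\[
\omega=\prod_{j\ge2}\varphi_j,\qquad S=\sum_{j\ge2}u_j,
\]
so that $F=F'\omega$. A \emph{weight} is a function $W(X)$ with $|W|\lesssim F'^mZ^{m'}$, where $m\in\{0,1,2\}$ and $m'$ is fixed. Let $Y'_p$ be $Y_p$ without the term $j=1$. Since $|Y_p'|^2\le|p|^4Z$, the product of $F'$ with a polynomial in $Y'$ is a weight.

\begin{lemma}\label{mult}
There is $t$, depending only on $\kappa$, such that $\|W\Phi\|\lesssim\|t^{\Np}\Phi\|$ for every weight $W$ and every $\Phi\in L^2(\Lambda_d^n)$.
\end{lemma}
\begin{proof}
Freeze the variables $x_I$. Since $\varphi\le1+C/N$, we have $F_n\le C^{|I|}F_{n-|I|}$. Also $Z_n\lesssim(1+|I|^2)Z_{n-|I|}$. By Lemma \ref{moments}, the function $D=|W|^2(x_I,\cdot)$ satisfies $\|D\|_2\lesssim C^{|I|}$, uniformly in $x_I$.

Expand
\[
\|W\Phi\|^2=\sum\int|W|^2\,\overline{\Phi_{I\cup A}}\,\Phi_{I\cup B},
\]
where the sum runs over pairwise disjoint $I,A,B$. For fixed $x_I$, the product of the two components depends only on $x_{A\cup B}$ and has mean zero in each of these variables. So it pairs only with $D_{A\cup B}$. Put $y_A=\|\Phi_{I\cup A}(x_I,\cdot)\|_2$. The sum over $A$ and $B$ is at most
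\begin{align*}
\sum_{A,B}y_Ay_B\|D_{A\cup B}\|_2&\le\Big(\sum_A2^{|A|}y_A^2\Big)\Big(\sum_{A,B}2^{-|A\cup B|}\|D_{A\cup B}\|_2^2\Big)^{1/2}\\
&=\|D\|_2\sum_A2^{|A|}y_A^2 .
\end{align*}
Integrating over $x_I$ and summing over $I$ gives the claim with $t^2=C+2$.
\end{proof}

\begin{lemma}\label{omega}
We have $0\le\omega\lesssim1$ and $P_1|\omega-1|^2+|P_1\omega^2-1|\lesssim Z/N$.
\end{lemma}
\begin{proof}
The first claim follows from $0\le\varphi\le1+C/N$. Let $S_2=\sum u_j^2$. If $S_2\le\frac14$, then $\ln\omega=-S+O(S_2)$, and so $|\omega-1+S|\lesssim S^2+S_2$. If $S_2>\frac14$, this inequality holds because $\omega$ is bounded. It implies $|\omega-1|^2\lesssim S^2+S_2$. Now use $P_1S=0$ and $P_1(S^2+S_2)\lesssim Z/N$.
\end{proof}

For $0\le r\le3$ define the bracket
\[
[\alpha^1,\dots,\alpha^r]=\sum_{j_1,\dots,j_r\ge2\text{ distinct}}\alpha^1_{j_1}\cdots\alpha^r_{j_r}\prod_{l\notin\{1,j_1,\dots,j_r\}}(1-u_l).
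\]
Two vector entries are multiplied by the dot product. A subscript $m$ selects the terms with exactly $m$ factors $-u_l$, and a subscript ${\ge}m$ those with at least $m$.

\begin{lemma}\label{bracket}
Let the $\alpha^i$ be real with mean zero, let $W$ be a weight, and let $m\le2$. Then
\[
\big\|WP_1\big(e^{-ikx_1}[\alpha^1,\dots,\alpha^r]_{\ge m}\big)\big\|^2\lesssim N^{r-m}\big(|\hat\alpha^1|^2*\cdots*|\hat\alpha^r|^2*\pi_m\big)(k),
\]
where $\pi_m\ge0$ and $\sum_k\pi_m(k)\le1$. For $[\,\cdot\,]_0$ the bound holds with $m=0$ and without $\pi_m$. If $j_1$ is frozen at one value, the bound gains a factor $1/N$.
\end{lemma}
\begin{proof}
A product with $l$ factors $-u$ lies in a single Hoeffding sector $I$ of $X$, with $|I|=r+l$. There are $\binom n{r+l}$ such sectors, each containing $(r+l)!/l!$ products. After the projection in $x_1$, each product has squared norm
\[
\big(|\hat\alpha^1|^2*\cdots*|\hat\alpha^r|^2*(|\hat u|^2)^{*l}\big)(k).
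\]
Apply Lemma \ref{mult} and note that
\[
t^{2(r+l)}\binom n{r+l}\Big(\frac{(r+l)!}{l!}\Big)^2\lesssim N^r\frac{(CN)^l}{l!}.
\]
Since $\sum|\hat u_p|^2\lesssim N^{-2}$, summing over $l\ge m$ proves the bound. The other two claims follow from the same count.
\end{proof}

\section{The Residual for All Regions}\label{sres}

We prove Proposition \ref{pres}. Let $\mathsf J=\sum_{j\ne k;\ j,k\ge2}J(x_j-x_k)$, so that $P_1[\nabla u,\nabla u]_0=\mathsf J$. Equation \eqref{pair} and the choice $U=2(N-2)J$ give
\begin{equation}\label{res}
(H_N-E)F=\sum_{i=1}^Nr_i,\qquad r_1=F'\Big(\tfrac12[\rho]-[\nabla u,\nabla u]+\omega\mathsf J\Big).
\end{equation}
Here $r_i$ is obtained from $r_1$ by exchanging $x_1$ and $x_i$. Write $\Omega^1=[\nabla u]$ and $\Omega^2=[\nabla u,\nabla u]$. By Lemma \ref{two},
\begin{equation}\label{J}
\|\hat J\|_1\lesssim N^{-1},\qquad\hat J_p\lesssim N^{-2}\la p\ra^{-2},\qquad(\hat J*\hat J)(k)\lesssim N^{-4}T_k .
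\end{equation}

\begin{lemma}\label{reduce}
Let $\|\Psi\|_\cH\le1$, let $W$ be a weight, and let $e=e^{ipx_1}$ with $p$ bounded. Then $\|WP_1(e\Omega^r_0)\|\lesssim N^{-r/2}$ for $r=1,2$, and
\begin{align*}
|\la\Psi,We\Omega^1-WP_1(e\Omega^1_0)\ra|&\lesssim N^{-1},\\
|\la\Psi,We\Omega^2-WP_1(e\Omega^2_0)\ra|&\lesssim N^{-1}\delta^{1/2},\\
|\la\Psi,We[\rho]\ra|&\lesssim N^{-3/2}.
\end{align*}
\end{lemma}
\begin{proof}
Let $\Phi=We\Omega^r$. By \eqref{Theta},
\[
\la\Psi,\Phi\ra=\la\Psi,P_1\Phi\ra+\la\Theta,\Phi\ra-\la\Psi,P_1(S\Phi)\ra+\sum_{j\ge2}\la Q_j\Psi,P_1(u_j\Phi)\ra .
\]
Put $\|\Phi\|_{-1}^2=\sum_k\la k\ra^{-2}\|P_1(e^{-ikx_1}\Phi)\|^2$. Since $P_1\Theta=0$, Proposition \ref{pbec} gives
\begin{equation}\label{three}
|\la\Psi,\Phi-P_1\Phi\ra|\lesssim N^{-1/2}\|\Phi\|_{-1}+\|P_1(S\Phi)\|+N^{1/2}\max_j\|P_1(u_j\Phi)\| .
\end{equation}

By Lemma \ref{bracket} and \eqref{J}, every Fourier coefficient in $x_1$ of $W\Omega_0^r$ has squared norm $O(N^{-r})$. For $W\Omega^r_{\ge1}$ the squared norms are $O(N^{-r-1})$, and their sum is $O(N^{-1})$. Splitting the sum over $k$ at $|k|=N$ and using Lemma \ref{lattice}, we find
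\[
\|W\Omega^r_{\ge1}\|_{-1}^2\lesssim N^{-r},\qquad\|W\Omega_0^1\|_{-1}^2\lesssim N^{-1},
\]
and
\[
\|W\Omega^2_0\|_{-1}^2\lesssim N^{-2}\sum_{|k|\le N}\frac{T_k}{\la k\ra^2}+N^{-2}\lesssim\frac\delta N .
\]
Multiplication by $e$ changes these norms by a bounded factor.

For the last two terms in \eqref{three}, replace $u$ by $u^\circ=u+\|u\|_2^2$. This changes them by $O(N^{-1-r/2})$. We have
\[
\sum_ju^\circ_j\Omega^1=[u^\circ\varphi,\nabla u]+[u^\circ\nabla u],\qquad
\sum_ju^\circ_j\Omega^2=[u^\circ\varphi,\nabla u,\nabla u]+2[u^\circ\nabla u,\nabla u].
\]
The same identities hold for a single $j$, with the first index frozen. Both new entries have mean zero. Moreover $\|u^\circ\varphi\|_2\lesssim1/N$, and $u^\circ\nabla u=\frac12\nabla(u^\circ)^2$ has Fourier coefficients $O(N^{-2})$ by Lemma \ref{two}(2). Lemma \ref{bracket} yields
\[
\|P_1(S\Phi)\|^2+N\|P_1(u_j\Phi)\|^2\lesssim N^{r+1}N^{-2}N^{-2r}+N^rN^{-4}N^{-(r-1)}\lesssim N^{-r-1}.
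\]
This proves the claims on $\Omega^1$ and $\Omega^2$.

Finally write $\rho=\rho_0+(\int\rho)\varphi$, where $\int\rho=\int\rho u=O(N^{-5/2})$. The second part adds $O(N^{-3/2})\omega$ to $[\rho]$. For the first, Lemma \ref{bracket} gives
\[
\|W[\rho_0]\|^2\lesssim N\|\rho_0\|_2^2\lesssim N^{-2},\qquad\|WP_1(e[\rho_0])\|^2\lesssim N\|\rho_0\|_1^2\lesssim N^{-3}.
\]
Use $\|Q_1\Psi\|\lesssim N^{-1/2}$ to conclude.
\end{proof}

\noindent\emph{Proof of Proposition \ref{pres}.} Let $\Psi$ be symmetric with $\|\Psi\|_\cH\le1$. Then
\[
\la\Psi,(H_N-E)F\sP\ra=N\la\Psi,\sP r_1\ra-2N\la\Psi,\nabla_1F\cdot\nabla_1\sP\ra-\la\Psi,F\Delta\sP\ra ,
\]
where $\Delta=\sum_i\Delta_{x_i}$. For any polynomial, we have a finite expansion
\begin{equation}\label{taylor}
\sP(Y)=\sP(Y')+N^{-1/2}\sum_ke^{ikx_1}\tilde\sP_k(Y')
\end{equation}
with polynomials $\tilde\sP_k$ whose coefficients are bounded.

\emph{First term.} For every weight, Lemmas \ref{mult} and \ref{omega} give
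\[
\|W\mathsf J\|\lesssim N\|J\|_2\lesssim N^{-1},\qquad\|W(\omega-1)\mathsf J\|\lesssim N^{-3/2}.
\]
Insert \eqref{res} and \eqref{taylor}, and apply Lemma \ref{reduce}. In the part containing $\sP(Y')$, the two terms with $\mathsf J$ cancel, leaving $O(N^{-1}\delta^{1/2})$. The other part is $O(N^{-1/2}N^{-1})$. Hence $N\la\Psi,\sP r_1\ra=O(\delta^{1/2})$.

\emph{Second term.} We have
\[
-\nabla_1F\cdot\nabla_1\sP=N^{-1/2}F'\sum_pe^{ipx_1}\,ip\cdot\Omega^1\,\partial_p\sP,
\qquad P_1(e^{ipx_1}ip\cdot\Omega_0^1)=\sqrt Np^2\hat u_pY_p' .
\]
By \eqref{taylor} and Lemma \ref{reduce}, the second term equals
\[
\sum_p2Np^2\hat u_p\la\Psi,F'Y'_p\,\partial_p\sP(Y')\ra+O(N^{-1/2}).
\]
By Lemma \ref{omega} and \eqref{taylor}, we may replace $F'$ and $Y'$ by $F$ and $Y$ at a cost $O(N^{-1/2})$. By Lemma \ref{two}(1), $2Np^2\hat u_p=\varepsilon_p-p^2+O(1/N)$.

\emph{Third term.} The chain rule gives
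\[
-\Delta\sP=\sum_pp^2(Y_p\partial_p-\partial_p\partial_{-p})\sP+N^{-1/2}\sum_{p+q\ne0}p\cdot q\,Y_{p+q}\partial_p\partial_q\sP .
\]
The last sum contributes $O(N^{-1/2})$ by Lemma \ref{moments}.

The three terms add up to $\la\Psi,F\,\mathsf L\sP\ra+O(\delta^{1/2})$.\qed

\section{The Energy of the Jastrow State}\label{sdiag}

We prove Proposition \ref{pdiag}. Write $\varphi^2=c_1(1-\tilde u)$ with $\int\tilde u=0$. Then $c_1=1+\|u\|_2^2$, so $c_1^n=1+O(1/N)$. By Lemma \ref{two},
\begin{equation}\label{ut}
|\hat{\tilde u}_p-2\hat u_p|\lesssim b_p,\qquad|\hat{\tilde u}_p|\lesssim N^{-1}p^{-2},\qquad N\hat{\tilde u}_p\ge-C/N .
\end{equation}
Let $[\,\cdot\,]^\sim$, $\tilde J$ and $\tilde{\mathsf J}$ be defined with $\tilde u$ in place of $u$. Lemma \ref{bracket} applies to these brackets too. Let $D_m$ be the Hoeffding component of $F'^2$ on a set of $m$ variables. By translation invariance, $D_1=0$ and $D_2$ is a function of the difference of its variables.

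\begin{lemma}\label{corr}
We have $\|D_3\|_2\lesssim N^{-2}$ and $|\hat D_2(p)|\lesssim N^{-1}p^{-2}+z_p$, where $\sum z_p^2\lesssim N^{-3}$.
\end{lemma}
\begin{proof}
Let $m\in\{2,3\}$. By Lemmas \ref{moments} and \ref{omega}, $\|P_1F^2-F'^2\|\lesssim1/N$. So by \eqref{sym}, the component of $F^2$ on $\{1,\dots,m\}$ is $D_m+O(N^{-1-m/2})$ in $L^2$.

On the other hand, Lemma \ref{bracket} with $r=0$ gives
\[
F^2=F'^2\Big(1-\sum_{j\ge2}\tilde u_j\Big)+O(1/N)
\]
in $L^2$, with an error that is symmetric in $X$. Take the component on $\{1,\dots,m\}$. By \eqref{sym} in the variables $X$, the error becomes $O(N^{-(m+1)/2})$. Each index $j>m$ contributes $-\tilde u*_1D_m$, where the convolution is in the first variable. For $m=2$, the index $j=2$ contributes $-D_0\tilde u(x_1-x_2)$. For $m=3$, the indices $j=2,3$ contribute at most $2\|\tilde u\|_2\|D_2\|_2\lesssim N^{-2}$ in norm. Therefore
\[
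D_m+(N-m)\,\tilde u*_1D_m=-\mathbf 1(m=2)D_0\,\tilde u(x_1-x_2)+O(N^{-(m+1)/2}).
\]
By \eqref{ut}, the Fourier multiplier $1+(N-m)\hat{\tilde u}_p$ is at least $\frac12$. Both claims follow.
\end{proof}

By \eqref{res} and $\varphi\nabla u=\frac{c_1}2\nabla\tilde u$, we have $\la F,(H_N-E)F\ra=N\int F'^2\,\Xi\,dX$, where
\[
\Xi=\frac{c_1^{n-1}}2P_1[\rho\varphi]^\sim-\frac{c_1^n}4P_1[\nabla\tilde u,\nabla\tilde u]^\sim+\mathsf J\,P_1\omega^2 .
\]
We may discard any part $\Xi'$ of $\Xi$ with $\|F'\Xi'\|\lesssim N^{-2}$.

The first term is of this kind. Indeed, $\int\rho\varphi=0$ gives $P_1[\rho\varphi]^\sim_0=0$, and Lemma \ref{bracket} bounds the norm of the rest by $C\|\rho\varphi\|_1\lesssim N^{-2}$. The same lemma lets us discard $P_1[\nabla\tilde u,\nabla\tilde u]^\sim_{\ge2}$ and replace $c_1^n$ by $1$. Lemmas \ref{mult} and \ref{omega} let us replace $P_1\omega^2$ by $1$. What remains is
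\[
\mathsf J-\tfrac14\tilde{\mathsf J}-\tfrac14P_1[\nabla\tilde u,\nabla\tilde u]_1^\sim .
\]

The last term lies in the sector $\Np=3$ and has norm $O(N^{-3/2})$. The part of $F'^2$ in that sector has norm $O(N^{3/2}\|D_3\|_2)=O(N^{-1/2})$. So this term contributes $O(1/N)$ to the energy.

By \eqref{ut}, the Fourier coefficients of $J-\frac14\tilde J$ are $O(b_p/N)$. By Lemmas \ref{corr} and \ref{two}(2), the first two terms contribute at most
\[
CN^3\sum_{p\ne0}\frac{b_p}N\Big(\frac1{Np^2}+z_p\Big)\lesssim\delta+\frac1N .
\]
This proves Proposition \ref{pdiag}.\qed

\section{Completeness of the Correlated States}\label{scomp}

We prove Proposition \ref{pcomp}. Regard $x_1,\dots,x_N$ as independent uniform points. For fixed labels, the law of the $Y_p$ does not depend on $d$. By the central limit theorem they converge jointly to standard complex Gaussians $\mathsf Y_p$, independent except for $\mathsf Y_{-p}=\overline{\mathsf Y_p}$. By Lemma \ref{two}(1), $N\hat u_p$ converges to a limit $\sigma_p^\infty\ge0$, which vanishes unless the label is soft. Also $|N\hat u_p|$ is bounded by a fixed square-summable function of the label.

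\emph{Step 1: The limit of $F$.} Write $u_{ij}=u(x_i-x_j)$. Lemma \ref{two}(2) gives $\|u\|_4^4\lesssim N^{-3}$. Hence $\max|u_{ij}|\le\frac12$ with probability tending to one. The mean of $\sum_{i<j}|u_{ij}|^3$ is at most $N^2\|u\|_2\|u\|_4^2$, which tends to zero. The $u_{ij}$ are pairwise independent, so $\sum_{i<j}u_{ij}^2$ has variance $O(1/N)$. Its mean converges. Thus, in probability,
\[
\ln F=-\frac12\sum_{p\ne0}N\hat u_p(|Y_p|^2-1)+\mathrm{const}+o(1).
\]
The tails of this series are uniformly small in $L^2$. So $F$ converges in law, jointly with the $Y_p$, to
\[
\mathsf F=c\exp\Big(-\frac12\sum_{p\text{ soft}}\sigma_p^\infty(|\mathsf Y_p|^2-1)\Big),\qquad c>0 .
\]
Lemma \ref{moments} provides uniform integrability. Hence, for polynomials $\sP$ and $\sP'$ in soft variables,
\begin{equation}\label{limit}
\|\sP'(Y)-F\sP(Y)\|\to\|\sP'(\mathsf Y)-\mathsf F\sP(\mathsf Y)\| .
\end{equation}
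The function $\mathsf F$ is almost surely positive, and $\mathsf F^2$ is a multiple of the density of a nondegenerate product Gaussian measure. Polynomials are dense in the $L^2$ space of such a measure. So the functions $\mathsf F\sP$ are dense in the $L^2$ space of the soft variables, and $\mathsf F\sP\ne0$ whenever $\sP\ne0$.

\emph{Step 2: Approximation of low-energy states.} Let $\Pi_M$ project onto the states with $\Np\le M$ and $n_{>M}=0$. Since $1-\Pi_M\le\Np/M+n_{>M}$, Proposition \ref{pbec} gives
\[
\|(1-\Pi_M)\Psi\|^2\lesssim M^{-1}\|\Psi\|_\cH^2 .
\]
Fix $M$ so that the right side is at most $\frac\eta4\|\Psi\|_\cH^2$.

For large $N$, the range of $\Pi_M$ is contained in the span of a fixed finite family of orthonormal occupation states with soft labels. Up to a convergent factor, each of them has the form
\[
N^{-r/2}\sum_{j_1,\dots,j_r\text{ distinct}}e^{ip_1x_{j_1}}\cdots e^{ip_rx_{j_r}} .
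\]
Remove the restriction to distinct indices by inclusion-exclusion. A coincidence of exactly two indices with opposite momenta gives a constant factor, and any other coincidence gives a term which is $O(N^{-1/2})$ in $L^2$. So each of these states differs by $o(1)$ from a fixed polynomial in $Y$. By Step 1, each is approximated to any prescribed accuracy, for large $N$, by $F\sP$ with a fixed polynomial $\sP$.

\emph{Step 3: Choice of $\mathcal A$.} Let $\mathcal A$ consist of all $\alpha$ with $\sum\alpha_p\le m$ that are supported in a finite symmetric set of soft labels. The corresponding $\sP_\alpha$ form a basis of the polynomials of degree at most $m$ in these variables, and they converge to such a basis. So \eqref{limit} gives (2). If $m$ and the set of labels are large enough, then Step 2 gives (3), and $\varepsilon_p\ge p^2\ge4\pi^2$ gives (1).\qed

\end{document}
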